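\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\hh}{\mathcal H}
\newcommand{\mm}{\mathcal M}
\newcommand{\pp}{\mathcal P}
\newcommand{\jj}{\mathcal J}
\newcommand{\LK}{\mathcal L_K}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\norm}[1]{\left\|#1\right\|}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{mth}[lemma]{Main Theorem}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title[Rotating extremal horizons]{Axial symmetry of space-times containing a rotating extremal horizon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
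We show that a rotating degenerate Killing horizon with compact sections forces a second symmetry on the surrounding space-time. The result is local and holds in all dimensions, with a cosmological constant, scalar fields and form fields. The symmetry always exists to infinite order along the horizon. It is exact for analytic solutions, and also for smooth ones when the horizon Killing field is timelike to second order.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected oriented manifold of dimension $n\geq1$, and let $g$ be a Lorentzian metric on $\mm=\R_v\times(-r_0,r_0)_r\times\Sigma$ of the form
\begin{equation}\label{gnc}
g=2\,dv\,(dr+r\hat\beta)+r^2\hat\mu\,dv^2+\hat\gamma .
\end{equation}
Here $\hat\mu$, $\hat\beta$ and $\hat\gamma$ are a function, a $1$-form and a Riemannian metric on $\Sigma$, which depend smoothly on $r$ and do not depend on $v$. Their values at $r=0$ are denoted by $\mu,\beta,\gamma$. This is the general form of a space-time near a compact section of a degenerate, or extremal, Killing horizon. The horizon is $\hh=\{r=0\}$ and the Killing field is $k=\partial_v$. The horizon is called \emph{rotating} if $\beta$ is not exact.

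Dunajski and Lucietti \cite{DL} discovered that, when $g$ is an Einstein metric and $\hh$ is rotating, the section $(\Sigma,\gamma)$ has a non-zero Killing field $K$. Their theorem was completed in \cite{CDKL} and extended to matter fields in \cite{CKL} and \cite{Co}. These results concern the data at $r=0$. They leave the question of whether $K$ comes from a symmetry of the space-time itself. At first order in $r$, the same question arises in the work of Li and Lucietti \cite{LL}, who determined the transverse deformations of the extremal Kerr horizon under the assumption that they are axisymmetric.

We answer this question for the theories with action
\begin{equation}\label{action}
\int\Big(R-|d\Phi|_G^2-V(\Phi)-f_{IJ}(\Phi)\langle F^I,F^J\rangle\Big)\vol_g+\int\omega_{\rm top}.
\end{equation}
The scalar field $\Phi$ is a map into a Riemannian manifold $(\mathcal Y,G)$, and the potential $V$ is arbitrary. The $F^I$ are finitely many closed forms of degrees between $1$ and $n+1$. The matrix $(f_{IJ})$ is symmetric, positive definite, and couples only forms of equal degree. Finally, $\omega_{\rm top}$ is a sum of terms $\Phi^*\varpi\wedge F^{I_1}\wedge\dots\wedge F^{I_l}$, with $\varpi$ a form on $\mathcal Y$, and of constant multiples of Chern--Simons terms $C^{I_0}\wedge F^{I_1}\wedge\dots\wedge F^{I_l}$, where $F^I=dC^I$ locally. Examples are vacuum and Einstein--Maxwell theory with any cosmological constant, and the bosonic parts of minimal five-dimensional and of eleven-dimensional supergravity.

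\smallskip
{\bf Main Theorem.} {\it Let $(g,\Phi,F)$ be a smooth $k$-invariant solution with a rotating extremal horizon. Then $K$ extends to a vector field near $\hh$, commuting with $k$, which preserves $g$, $\Phi$ and $F$ to infinite order along $\hh$. If the solution is real analytic, or if $\mu<0$ on $\Sigma$, this vector field is an exact symmetry near $\hh$, and the solution is axisymmetric there.}
\smallskip

Nothing is assumed at infinity. The condition $\mu<0$ means that $g(k,k)\leq-cr^2$ near $\hh$ for some $c>0$. It holds, for example, for the BMPV horizon and for the extremal Kerr--Newman horizon with $|a|<M/2$.

The hypotheses differ from those of Hawking's rigidity theorem \cite{Ha} and of its versions in higher dimensions \cite{HIW,MI} and for degenerate horizons \cite{HI}. There one is given a Killing field which is not normal to the horizon, and one constructs the normal one. Here only the normal one is given. A related phenomenon was known in explicit families: non-uniform supersymmetric black rings \cite{HR} and superposed BMPV black holes \cite{Ca} were found to have non-smooth horizons.

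The mechanism is as follows. A $k$-invariant perturbation of the near-horizon geometry which behaves like $r^j$ and is not invariant under $K$ cannot have a positive integer exponent $j$. It therefore cannot occur in a Taylor series. Scaling exponents were related to the smoothness of extremal horizons in \cite{HKS}. In vacuum, Durkee and Reall \cite{DR} obtained these exponents from a self-adjoint operator on $\Sigma$, by decoupling the equation for a component of the Weyl tensor. We use the symmetry of the second variation of \eqref{action} instead, so that no decoupling is needed. To remove analyticity, we improve vanishing of infinite order to exponential vanishing before applying a Carleman inequality. This two-step scheme is due to Regbaoui \cite{Re}. The combination of a geodesic gauge with transport equations and Carleman inequalities appears in \cite{Bi} and \cite{AIK}.

Two cases are not covered. For smooth non-analytic solutions with $\mu\geq0$ somewhere, we obtain the symmetry only to infinite order. We also do not treat charged matter or non-abelian gauge fields.

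Section 2 deals with the near-horizon geometry and its linear perturbations. In Section 3 we choose a suitable section of the horizon, prove the invariance of the Taylor series, and then treat the smooth case. A curvature computation and two Carleman inequalities are postponed to the appendices.

\section{The theorem on near-horizon geometries}

\subsection{Preliminaries on the field equations}

We write $\Psi=(g,\Phi,F)$ and use three properties of the Euler--Lagrange equations of \eqref{action}. First, whenever $g(U,U')=0$,
\begin{equation}\label{einstein}
\Ric(U,U')=G(d\Phi\,U,d\Phi\,U')+f_{IJ}\langle\iota_UF^I,\iota_{U'}F^J\rangle .
\end{equation}
If $U$ is null, then $\langle\iota_UF,\iota_UF\rangle$ is the squared norm of the restriction of $\iota_UF$ to any spacelike complement of $U$ in $U^\perp$.

Second, $d(f_{IJ}*F^J)$ is a sum of exterior products of the $F^J$ and of forms pulled back by $\Phi$.

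Third, write a perturbation of a solution $\Psi$ as $\psi=(h,a,\chi)$, where $\delta g=h$, $\delta F^I=da^I$ and $\delta\Phi=\chi$. The linearized equations read $\pp_\Psi\psi=0$, where $\pp_\Psi$ is the Hessian of the action. This operator is formally self-adjoint for the measure $\vol_g$ and the pairing
$$
\langle\psi,\psi'\rangle=h^{\mu\nu}h'_{\mu\nu}+f_{IJ}\langle a^I,a'^J\rangle+G(\chi,\chi').
$$
Up to terms of order at most one, its three components are
\begin{equation}\label{symbol}
\begin{gathered}
\tfrac12\Box_gh_{\mu\nu}-\nabla_{(\mu}(\dv h)_{\nu)}+\tfrac12\nabla_\mu\nabla_\nu\tr h
+\tfrac12g_{\mu\nu}(\dv\dv h-\Box_g\tr h),\\
-2d^*da^I,\qquad 2\Box_g\chi .
\end{gathered}
\end{equation}

\subsection{Preliminaries on extremal horizons}\label{prelim}

The kernel of the operator $w\mapsto\Delta_\gamma w-\langle\beta,dw\rangle$ on $\Sigma$ consists of the constants. By the Krein--Rutman theorem, the kernel of its adjoint is spanned by a positive function $\Gamma$. As in \cite{DL}, we define the vector field $K$ on $\Sigma$ by
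$$
K^\flat=\Gamma\beta+d\Gamma,\qquad\text{so that}\quad\dv_\gamma K=0 .
$$
If the horizon is rotating, then $K\not\equiv0$. We replace $r$ by $\rho=r/\Gamma$ and put $L=\partial_\rho$, so that $\iota_Lg=\Gamma\,dv$. Vector fields on $\Sigma$, and $K$ in particular, are extended to $\mm$ by means of the product coordinates $(v,\rho,x)$. The restriction of a covariant tensor to the surfaces on which $v$ and $\rho$ are constant is denoted by $|_\Sigma$.

Since $\Ric(k,k)=0$ on a Killing horizon, \eqref{einstein} gives $\iota_kF^I|_\Sigma=0$ at $\rho=0$. Hence each $F^I$ has the form
\begin{equation}\label{Fform}
\omega_1+d\rho\wedge\omega_2+\rho\,dv\wedge\omega_3+dv\wedge d\rho\wedge\omega_4,
\end{equation}
where the $\omega_i$ are forms on $\Sigma$ which are smooth in $\rho$. Let $\delta_\epsilon(v,\rho,x)=(v/\epsilon,\epsilon\rho,x)$. The family of solutions $\delta_\epsilon^*\Psi$ extends smoothly to $\epsilon=0$. Its limit $\Psi_0=(g_0,\Phi_0,F_0)$ is again a solution, called the \emph{near-horizon geometry}. The map $\Phi_0$ depends only on $x$, and
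\begin{equation}\label{nhg}
g_0=\Gamma\,(2\,dv\,d\rho+A\rho^2dv^2)+\gamma_{ij}(dx^i+\rho K^idv)(dx^j+\rho K^jdv),
\end{equation}
where the function $A$ on $\Sigma$ is defined by $\Gamma A=\Gamma^2\mu-|K|^2$. The vector fields
$$
L=\partial_\rho,\qquad N=\partial_v-\tfrac12A\rho^2\partial_\rho-\rho K
$$
are null for $g_0$ and orthogonal to $T\Sigma$, and $g_0(L,N)=\Gamma$.

\begin{notation}
A \emph{component} of a covariant tensor is obtained by inserting $N$ or $L$ in some of its slots and restricting the others to $T\Sigma$. It is a tensor on $\Sigma$ depending on $(v,\rho)$. Its \emph{weight} is the number of $N$'s minus the number of $L$'s.
\end{notation}

\subsection{Symmetries of the near-horizon geometry}

The next proposition is the intrinsic rigidity theorem of \cite{DL,CDKL,CKL,Co}. We include a proof for the theories \eqref{action}.

\begin{proposition}\label{intrinsic}
The function $A$ is constant, and $K$ preserves $\gamma$, $\Gamma$ and $\Phi_0$. All non-zero components of the $F_0^I$ have weight $0$, do not depend on $(v,\rho)$, and are preserved by $K$.
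\end{proposition}

\begin{proof}
By \eqref{einstein} and Lemma \ref{curv}(a), at $\rho=1$ we have
$$
\tfrac14|\LK\gamma|^2+|d\Phi_0\,K|^2+f_{IJ}\langle\iota_NF_0^I|_\Sigma,\iota_NF_0^J|_\Sigma\rangle
=-\tfrac12\dv_\gamma(\Gamma\nabla A+AK).
$$
Integration over $\Sigma$ shows that each term on the left vanishes. So does the right-hand side. Multiplying it by $A$ and integrating, we get $\int\Gamma|\nabla A|^2=0$.

By scaling, $\iota_NF_0^I|_\Sigma=0$ for every $\rho$. By \eqref{Fform}, $\iota_LF_0^I|_\Sigma=0$, and the two components of weight $0$ are the values of $\omega_1$ and $\omega_4$ at $\rho=0$. It follows from \eqref{einstein} that $\Ric(N,X)=0$ for $X\in T\Sigma$. By Lemma \ref{curv}(b), the function $u=K\log\Gamma$ satisfies $du=\Gamma^{-1}uK^\flat$. Since $u$ vanishes at a maximum of $\Gamma$, it vanishes identically.

Finally, let $\omega$ be a form whose non-zero components have weight $0$ and do not depend on $(v,\rho)$. As $A$ is constant, the flow of $N$ permutes the surfaces $\{(v,\rho)\}\times\Sigma$, and Cartan's formula gives
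$$
(\iota_Nd\omega)|_\Sigma=-\rho\,\LK(\omega|_\Sigma).
$$
The left-hand side vanishes for $\omega=F_0^I$, which is closed. It also vanishes for $\omega=f_{IJ}*F_0^J$, by the field equations. So $F_0^I|_\Sigma$ and $(*F_0^I)|_\Sigma=\pm\Gamma^{-1}*_\gamma(\iota_L\iota_NF_0^I)|_\Sigma$ are preserved by $K$.
\end{proof}

In particular, the flow of $K$ acts on sections of $\Phi_0^*T\mathcal Y$, and we write $\LK$ for its generator there too. We use $\gamma$, $f_{IJ}(\Phi_0)$, $G$ and the measure $\Gamma\vol_\gamma$ to define a positive scalar product $(\cdot,\cdot)$ on tensors over $\Sigma$. The operator $\LK$ is skew-symmetric for it.

\subsection{The linearized operator in the radial gauge}

Write $\pp_0=\pp_{\Psi_0}$. A perturbation is called \emph{radial} if $\iota_Lh=0$ and $\iota_La^I=0$. It is then determined by its components of weights $0$, $1$ and $2$,
$$
\sigma=(h|_\Sigma,\,a|_\Sigma,\,\chi),\qquad b=(\iota_Nh|_\Sigma,\,\iota_Na|_\Sigma),\qquad c=h(N,N).
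$$
For radial $\psi$, we define $E_0,E_1,E_2$ by requiring that, for every radial $\psi'$,
$$
\int_\Sigma\langle\pp_0\psi,\psi'\rangle\,\Gamma\vol_\gamma=(E_0,\sigma')+(E_1,b')+(E_2,c').
$$
Since $g_0^{-1}=\Gamma^{-1}(N\otimes L+L\otimes N)+\gamma^{-1}$, the expression $E_w$ consists of components of $\pp_0\psi$ of weight $-w$, multiplied by constants and by $\Gamma^{-w}$.

\begin{lemma}\label{structure}
Let $\mathcal C=2\partial_v\partial_\rho-A\,\partial_\rho\rho^2\partial_\rho-(2\rho\partial_\rho+1)\LK$. Then
\begin{align*}
E_2&=T\partial_\rho^2\sigma,\\
E_1&=M\partial_\rho^2b+B\partial_\rho\sigma,\\
E_0&=H\mathcal C\sigma+O\sigma-B^*\partial_\rho b+T^*\partial_\rho^2c .
\end{align*}
Here $B$ and $O$ are differential operators on $\Sigma$ of orders at most $1$ and $2$. They do not depend on $(v,\rho)$, they commute with $\LK$, and $O=O^*$. The other operators are algebraic:
\begin{gather*}
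T\sigma=\tfrac12\Gamma^{-2}\tr_\gamma h,\qquad M(b_h,b_a)=-\Gamma^{-2}(b_h,2b_a),\\
H\sigma=\Gamma^{-1}\big(\tfrac12(h-\gamma\tr_\gamma h),\,2a,\,2\chi\big)\big|_\Sigma .
\end{gather*}
\end{lemma}

\begin{proof}
Call a differential operator on $\Sigma$ \emph{admissible} if it does not depend on $(v,\rho)$ and commutes with $\LK$. On components of weight $w$, put
$$
\mathcal D=\partial_v-\tfrac12A\rho^2\partial_\rho-\rho\LK+wA\rho .
$$
We agree that $\mathcal D$ raises the weight by one and that $\partial_\rho$ lowers it by one. Both commute with admissible operators. By Lemma \ref{curv}(c), covariant differentiation along $N$, $L$ and $T\Sigma$ acts on components as $\mathcal D$, $\partial_\rho$ and $\nabla^\gamma$ respectively, up to admissible algebraic terms of the same total weight.

The tensors $g_0$, $\vol_{g_0}$, $d\Phi_0$, $F_0^I$, and those pulled back from $\mathcal Y$, have only components of weight $0$, which are $K$-invariant and independent of $(v,\rho)$. Such components are annihilated by $\mathcal D$ and $\partial_\rho$, so the covariant derivatives of these tensors have the same property. Curvature terms are commutators of two covariant derivatives. Consequently, each component of $\pp_0\psi$ is a sum of terms of its own weight. Each term is obtained by applying to a component of $\psi$ a word in $\mathcal D,\partial_\rho$ and an admissible operator, of total order at most two.

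Only few such words exist. None lowers the weight by $3$ or $4$. The only one which lowers it by $2$ is $\partial_\rho^2$, and the only one which lowers it by $1$ is $\partial_\rho$. Apart from the identity, the words which preserve the weight $0$ are
$$
\partial_\rho\mathcal D=\tfrac12(\mathcal C-\LK),\qquad\mathcal D\partial_\rho=\tfrac12(\mathcal C+\LK).
$$
This gives the three formulas, with admissible operators $B'$ and $T'$ in place of $-B^*$ and $T^*$. The operators $T$, $M$, $H$ multiply second derivatives, so they are read off from \eqref{symbol}.

The form $\int\langle\pp_0\psi,\psi'\rangle\vol_{g_0}$ is symmetric on compactly supported radial perturbations, and $\vol_{g_0}=\Gamma\,dv\,d\rho\,\vol_\gamma$. The operator $H\mathcal C$ is symmetric, because $2\rho\partial_\rho+1$ and $\LK$ are skew-symmetric and commute with each other and with $H$. Hence $O=O^*$, $B'=-B^*$ and $T'=T^*$.
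\end{proof}

\subsection{The main theorem on near-horizon geometries}

Let $\psi$ be radial and independent of $v$. Put $\Theta=\rho\partial_\rho$, $b=\rho\tilde b$ and $c=\rho^2\tilde c$. Lemma \ref{structure} becomes
\begin{align}
\rho^2E_2&=\Theta(\Theta-1)T\sigma,\label{E2}\\
\rho E_1&=\Theta\big(M(\Theta+1)\tilde b+B\sigma\big),\label{E1}\\
E_0&=H\mathcal C\sigma+O\sigma-B^*(\Theta+1)\tilde b+T^*(\Theta+1)(\Theta+2)\tilde c,\label{E0}
\end{align}
where now $\mathcal C=-A\Theta(\Theta+1)-(2\Theta+1)\LK$.

\begin{notation}
Let $\pi$ be the pointwise orthogonal projection onto $\ker T$. It removes the trace of $h|_\Sigma$. It commutes with $H$ and $\LK$, it satisfies $\pi T^*=0$, and $H$ is positive definite on its range. We set
$$
S=\pi(O+B^*M^{-1}B)\pi .
$$
This operator is symmetric and commutes with $\LK$.
\end{notation}

\begin{proposition}\label{linear}
Let $j\geq1$, and let $\psi$ be a radial solution of $\pp_0\psi=0$ such that $\sigma,\tilde b,\tilde c$ are $\rho^j$ times tensors on $\Sigma$. If $j=1$, assume that $T\sigma=0$. Then $\LK\psi=0$.
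\end{proposition}

\begin{proof}
By \eqref{E2}, $T\sigma=0$ in all cases. By \eqref{E1}, $(j+1)\tilde b=-M^{-1}B\sigma$. Applying $\pi$ to \eqref{E0}, we obtain
$$
\big(S-Aj(j+1)H\big)\sigma=(2j+1)H\LK\sigma .
$$
Take the scalar product with $\LK\sigma$. The operator on the left is symmetric and commutes with the skew-symmetric operator $\LK$, so it contributes $0$. Hence $(H\LK\sigma,\LK\sigma)=0$, and $\LK\sigma=0$. It follows that $\LK\tilde b=0$. Since $T^*$ is injective, \eqref{E0} gives $\LK\tilde c=0$.
\end{proof}

\section{The main theorem on space-times with a rotating horizon}

\subsection{Special coordinates}

The coordinates \eqref{gnc} can be based on any section $\{v=w(x)\}$ of $\hh$, and the extension of $K$ depends on this choice. Let $\theta=\frac12\tr_\gamma\partial_r\hat\gamma|_{r=0}$ be the transverse null expansion of the section. The transformation law in the next proof is that of \cite{LL}.

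\begin{lemma}\label{section}
There is a section on which $\theta$ is constant. It has the same $\gamma$, $\beta$, $\Gamma$ and $K$ as the original one, and it is analytic if $g$ is.
\end{lemma}

\begin{proof}
The hypersurface $\hh$ is totally geodesic. On it, $\nabla_kk=0$ and $\nabla_Xk=-\frac12\beta(X)k$ for $X\in T\Sigma$. The tangent vectors to the new section are $X+dw(X)k$, so $\gamma$ and $\beta$ do not change.

The null normal $\ell$ of the new section with $g(\ell,k)=1$ satisfies $\ell^\flat=d(v-w)$ on $T\hh$. Its second fundamental form is therefore the restriction of $\nabla d(v-w)$, that is,
$$
\tfrac12\partial_r\hat\gamma|_{r=0}+\tfrac12(\beta\otimes dw+dw\otimes\beta)-\nabla^\gamma dw .
$$
The new expansion is $\theta-(\Delta_\gamma w-\langle\beta,dw\rangle)$. By the Fredholm alternative, we may choose $w$ so that it equals $\int\Gamma\theta/\int\Gamma$. If $g$ is analytic, then so are $w$ and $\Gamma$, by elliptic regularity.
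\end{proof}

From now on, the coordinates $(v,\rho,x)$ are based on such a section. The condition $\mu<0$ is not affected, since it means that $g(k,k)$ has a non-degenerate transverse maximum on $\hh$. Let $\T$ be the closure of the flow of $K$ in the isometry group of $(\Sigma,\gamma)$. This is a torus, of positive dimension when the horizon is rotating. It acts near $\hh$ through the variable $x$.

\begin{mth}\label{main}
Let $\Psi=(g,\Phi,F)$ be a smooth $k$-invariant solution of the field equations of \eqref{action}, with $g$ of the form \eqref{gnc}.
\begin{enumerate}
\item[(i)] The tensors $\LK g$, $d\Phi\,K$ and $\LK F^I$ vanish to infinite order on $\hh$.
\item[(ii)] If $\Psi$ is real analytic, it is $\T$-invariant in a neighborhood of $\hh$.
\item[(iii)] If $\mu<0$ on $\Sigma$, then $\Psi$ is $\T$-invariant in a neighborhood of $\hh$.
\end{enumerate}
\end{mth}

\subsection{Invariance of the Taylor series}

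\begin{proof}[Proof of {\rm(i)} and {\rm(ii)}]
Write $\Phi=\exp_{\Phi_0}\hat\chi$ near $\hh$. Let $g_j$, $F_j$, $\chi_j$ be the coefficients of $\epsilon^j$ in the Taylor series of $\delta_\epsilon^*g$, $\delta_\epsilon^*F$, $\delta_\epsilon^*\hat\chi$. For $j\geq1$, the forms $F_j$ are closed and, by \eqref{Fform}, their pull-backs to $\hh$ vanish. Therefore $F_j=da_j$, where $a_j=\int_0^\rho\iota_LF_j\,d\rho$. The perturbation $\psi_j=(g_j,a_j,\chi_j)$ is radial, and its components $\sigma,\tilde b,\tilde c$ are $\rho^j$ times tensors on $\Sigma$.

We show by induction that all coefficients are $K$-invariant. For $j=0$, this is Proposition \ref{intrinsic}. Let $j\geq1$, and assume it for all smaller indices. The flow $\tau_s$ of $K$ commutes with $\delta_\epsilon$. The families of solutions $\tau_s^*\delta_\epsilon^*\Psi$ and $\delta_\epsilon^*\Psi$ agree up to order $j-1$ in $\epsilon$, so the difference of their $j$-th coefficients solves the linearized equations at $\Psi_0$. Differentiating in $s$, we get
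$$
\pp_0\LK\psi_j=0 .
$$
For $j=1$, the function $\tr_\gamma g_1=2\rho\Gamma\theta$ is $K$-invariant by Lemma \ref{section}. So Proposition \ref{linear} applies to $\LK\psi_j$ for every $j\geq1$, and gives $\LK^2\psi_j=0$. As $\LK$ is skew-symmetric, $\LK\psi_j=0$. This proves (i).

If $\Psi$ is analytic, then so are the coordinates and the field $K$, and the tensors in (i) vanish near $\hh$. Invariance under the flow of $K$ passes to its closure.
\end{proof}

\subsection{Further notations}

In the rest of the proof we assume that $\mu<0$. Then $A<0$ and $\Gamma|A|>|K|^2$. We work in $\rho>0$. The other side is obtained by changing $(v,\rho)$ into $(-v,-\rho)$. After applying some $\delta_\epsilon$, we may assume that $\Psi$ is defined, and that $\hat\mu<0$, for $0\leq\rho\leq1$. Put $t=-\log\rho$, so that $\Theta=-\partial_t$.

We now express tensors by means of $e_0=\rho^{-1}\partial_v$, $e_1=\rho\partial_\rho$ and $T\Sigma$. We identify $\Phi^*T\mathcal Y$ with $\Phi_0^*T\mathcal Y$ by parallel transport in $\rho$. A $k$-invariant tensor thus becomes a $t$-dependent section of a fixed bundle over $\Sigma$. Let $\Diff^i$ denote the operators of order at most $i$ in $\partial_t$ and $\nabla^\gamma$ whose coefficients are smooth in $(\rho,x)\in[0,1]\times\Sigma$.

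By \eqref{gnc} and \eqref{Fform}, the components of $g$, $g^{-1}$, $d\Phi$ and $F$ are smooth up to $\rho=0$, where they agree with those of $\Psi_0$. Since $[e_1,e_0]=-e_0$, the same holds for the connection coefficients. Hence, on $k$-invariant tensors,
\begin{equation}\label{close}
\pp_\Psi-\pp_0\in\rho\,\Diff^2 .
\end{equation}
Because $e_0$ is uniformly timelike, $\Box_g\in\Diff^2$ is uniformly elliptic, with scalar principal symbol.

Consider the perturbation
$$
\psi=(h,a,\chi)=\Big(\LK g,\ \int_0^\rho\iota_L\LK F\,d\rho,\ d\Phi\,K\Big).
$$
It is $k$-invariant, and it is radial because $K\Gamma=0$. We have $da=\LK F$, and so $\pp_\Psi\psi=0$. By (i), $\psi$ is \emph{rapidly decreasing}: all its derivatives are $O(e^{-\lambda t})$ for every $\lambda$. We must show that $\psi=0$ for large $t$.

\begin{notation}
Let $\norm{u}_{i,\lambda}$ be the sum of the norms in $L^2([0,\infty)\times\Sigma,\,e^{2\lambda t}dt\,\vol_\gamma)$ of the derivatives of $u$ of order at most $i$. Let $|u|_\lambda$ be the norm of $e^{\lambda t}u$ in $L^2([0,\infty);H^{-2}(\Sigma))$. Put $\jj u(t)=-\int_t^\infty u$. The constants $C$ below do not depend on $\lambda$.
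\end{notation}

For rapidly decreasing $u$ and $\lambda+l>0$, an integration by parts gives
\begin{equation}\label{hardy}
(\lambda+l)\norm{u}_{i,\lambda}\leq\norm{(\Theta+l)u}_{i,\lambda},
\end{equation}
and likewise for $|\cdot|_\lambda$. In particular $\norm{\jj u}_{i,\lambda}\leq\lambda^{-1}\norm{u}_{i,\lambda}$.

The linearized equations are not elliptic in the radial gauge. The next lemma serves as a substitute.

\begin{lemma}\label{integro}
There are $R_1,R_2\in\Diff^2$ such that $\Box_g\psi=\jj R_1\psi+\jj^2R_2\psi$.
\end{lemma}

\begin{proof}
Put $\mathcal I^i=\partial_t\Diff^i+\Diff^i$. Let
$$
W=(\dv h-\tfrac12d\tr h,\ d^*a)\in\Diff^1\psi,\qquad W_1=\iota_{e_1}W .
$$
The linearized equations, with Einstein's equation written in Ricci form, say that modulo $\Diff^1\psi$,
\begin{equation}\label{wave}
\Box_gh_{\mu\nu}\equiv2\nabla_{(\mu}(\dv h-\tfrac12d\tr h)_{\nu)},\qquad\Box_ga\equiv-dd^*a,\qquad\Box_g\chi\equiv0 .
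\end{equation}
Thus $\Box_g\psi\equiv DW$, where $D$ is a first order operator with coefficients independent of $t$.

As $\psi$ is radial, $W_1=(\frac12\partial_t\tr h,0)$ modulo $\Diff^0\psi$. For any metric with $\iota_Lg=\Gamma dv$, equation \eqref{einstein} with $U=U'=L$ is Raychaudhuri's equation
$$
-\tfrac12\partial_\rho^2\log\det\hat\gamma-\tfrac14|\partial_\rho\hat\gamma|_{\hat\gamma}^2
=|\partial_\rho\Phi|^2+f_{IJ}\langle\iota_LF^I|_\Sigma,\iota_LF^J|_\Sigma\rangle_{\hat\gamma}.
$$
Since $\iota_Lda=\partial_\rho a$, its linearization contains no derivative of $\psi$ along $\Sigma$. It shows that $\partial_t^2\tr h\in\mathcal I^0\psi$, and hence that $\partial_tW_1\in\mathcal I^0\psi$.

Next, contract the first two equations of \eqref{wave} with $e_1$. The left-hand sides then belong to $\Diff^1\psi$, again because $\psi$ is radial. We get $\partial_tW\equiv D'W_1$ modulo $\Diff^1\psi$, where $D'$ is of first order and independent of $t$. Therefore $\partial_t^2W\in\mathcal I^1\psi$, and $\partial_t^2\Box_g\psi\in\mathcal I^2\psi$. Two integrations from $t=\infty$ finish the proof.
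\end{proof}

\subsection{Doubly exponential decay}

\begin{proposition}\label{decay}
For large $s$, the norm of $\psi$ in $H^2([s,s+1]\times\Sigma)$ is at most $\exp(-e^{s/13})$.
\end{proposition}

\begin{proof}
Let $u=\eta(t)\psi$, where $\eta$ is smooth, vanishes near $t=0$ and equals $1$ for $t\geq1$. Put $m(\lambda)=\norm{u}_{0,\lambda}+e^\lambda$, and let $\lambda$ be large.

We first bound the derivatives of $u$. The interior elliptic estimate for $e^{\lambda t}u$, together with interpolation, gives
$$
\norm{u}_{i+2,\lambda}\leq C\big(\norm{\Box_gu}_{i,\lambda}+\lambda^{i+2}\norm{u}_{0,\lambda}\big).
$$
By Lemma \ref{integro}, $\Box_gu-\jj R_1u-\jj^2R_2u$ is a fixed smooth section supported in $t\leq1$. So $\norm{\Box_gu}_{i,\lambda}\leq C\lambda^{-1}\norm{u}_{i+2,\lambda}+Ce^\lambda$. Absorbing the first term, we obtain
\begin{equation}\label{freq}
\norm{u}_{2,\lambda}\leq C\lambda^2m(\lambda),\qquad\norm{u}_{4,\lambda}\leq C\lambda^4m(\lambda).
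\end{equation}

Next we claim that
\begin{equation}\label{model}
|u|_{\lambda-1/2}\leq C\norm{\pp_0u}_{2,\lambda}.
\end{equation}
Denote the last norm by $\mathcal N$, and let $\sigma,\tilde b,\tilde c$ be the components of $u$. Since $\rho^{-1}N=e_0-\frac12Ae_1-K$, they are related to the components along $e_0,e_1,T\Sigma$ by an invertible map independent of $t$. By \eqref{E2}, \eqref{E1} and \eqref{hardy},
\begin{equation}\label{constr}
\norm{\sigma-\pi\sigma}_{2,\lambda}+\big\|M(\Theta+1)\tilde b+B\sigma\big\|_{2,\lambda}\leq C\mathcal N .
\end{equation}
Applying $\pi$ to \eqref{E0} then shows that $y=(\mathcal C+H^{-1}S)\pi\sigma$ satisfies $\norm{y}_{0,\lambda}\leq C\mathcal N$, where $H$ is inverted on $\ker T$. Now
$$
\mathcal C=|A|\Big(\Theta+\tfrac12-\frac{\LK}{|A|}\Big)^2-\frac{|A|}4-\frac{\LK^2}{|A|}.
$$
So $w=e^{-t/2}\tau^*_{t/|A|}\pi\sigma$ solves
$$
w''+S'w=|A|^{-1}e^{-t/2}\tau_{t/|A|}^*y,\qquad S'=|A|^{-1}H^{-1}S-\tfrac14-A^{-2}\LK^2 .
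$$
For the scalar product $(H\cdot,\cdot)$ on sections of $\ker T$, the operator $S'$ is symmetric and the maps $\tau_s^*$ are isometries. Lemma \ref{abstract}, with $\lambda+\frac12$ in place of $\lambda$, yields $\norm{\pi\sigma}_{0,\lambda-1/2}\leq C\mathcal N$.

By \eqref{constr}, the same bound holds for $\sigma$, and for $(\Theta+1)\tilde b$ with values in $H^{-1}(\Sigma)$. Applying $1-\pi$ to \eqref{E0}, we get it for $(\Theta+1)(\Theta+2)\tilde c$ with values in $H^{-2}(\Sigma)$. The claim follows from \eqref{hardy}.

The section $\pp_\Psi u$ is supported in $t\leq1$. Hence \eqref{model}, \eqref{close} and \eqref{freq} give
$$
|u|_\lambda\leq C\big(\norm{u}_{4,\lambda-1/2}+e^\lambda\big)\leq C\lambda^4m(\lambda-\tfrac12).
$$
On the other hand, $\norm{u}_{0,\lambda}^2\leq C|u|_\lambda\norm{u}_{2,\lambda}\leq C\lambda^2|u|_\lambda\,m(\lambda)$. Together, these imply
$$
m(\lambda)\leq C\lambda^6m(\lambda-\tfrac12).
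$$
By iteration and \eqref{freq}, $\norm{u}_{2,\lambda}\leq(C\lambda)^{12\lambda}$. The norm in the statement is therefore at most $e^{-\lambda s}(C\lambda)^{12\lambda}$, and it remains to choose $C\lambda=e^{s/13}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $\varphi=\lambda e^{t/14}$, and let $t_0$ be given by Lemma \ref{carleman}. This time, take $u=\eta(t-t_0)\psi$, and let $\norm{\cdot}$ be the norm of $L^2([t_0,\infty)\times\Sigma)$. By Proposition \ref{decay}, all the norms below are finite, and Lemma \ref{carleman} extends to $u$ by truncation.

For large $\lambda$ we have $\varphi''\leq\varphi'^2$. Writing $e^{2\varphi}=(e^{2\varphi})'/2\varphi'$ and integrating by parts, we get $\norm{e^\varphi\jj z}\leq2\norm{e^\varphi z/\varphi'}$. Lemmas \ref{integro} and \ref{carleman} now give
$$
\sum_{i\leq2}\big\|\varphi^{3/2-i}e^\varphi\nabla^iu\big\|
\leq C\norm{e^\varphi\Box_gu}
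\leq C\sum_{i\leq2}\big\|\varphi^{-1}e^\varphi\nabla^iu\big\|+Ce^{\varphi(t_0+1)} .
$$
For large $\lambda$, the sum on the right is absorbed by the one on the left, so $\norm{e^\varphi u}\leq Ce^{\varphi(t_0+1)}$. Letting $\lambda\to\infty$, we find that $\psi=0$ for $t>t_0+1$. Thus $K$ preserves $\Psi$ near $\hh$, and so does $\T$.
\end{proof}

\subsection{Optimality of the result}

Rotation is necessary. The four-dimensional Majumdar--Papapetrou solutions have analytic extremal horizons \cite{HH}, with $\beta=0$ and $\mu<0$, and they have no axial symmetry when the centers are not collinear. Moreover, isometries of $(\Sigma,\gamma)$ outside $\T$ need not extend. Katona and Lucietti \cite{KL} found five-dimensional solutions with smooth horizons of BMPV type and only one axial symmetry.

\appendix

\section{A lemma about near-horizon metrics}

Let $g_0$ be any metric of the form \eqref{nhg} with $\dv_\gamma K=0$. The letters $X,Y$ denote vector fields on $\Sigma$, and we put $u=K\log\Gamma$ and $\zeta_\pm=(d\Gamma\pm K^\flat)/2\Gamma$.

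\begin{lemma}\label{curv}
{\rm(a)} One has
$$
\Ric(N,N)=-\tfrac14\rho^2|\LK\gamma|^2-\tfrac12\rho^2\dv_\gamma(\Gamma\nabla A+AK).
$$

{\rm(b)} If $\LK\gamma=0$ and $A$ is constant, then $\Ric(N,X)=\frac12\rho\,(du-\Gamma^{-1}uK^\flat)(X)$.

{\rm(c)} If moreover $u=0$, then
\begin{align*}
\nabla_NN&=-A\rho N,&\nabla_NL&=A\rho L-\Gamma\zeta_-^\sharp,&\nabla_NX&=\zeta_-(X)N-\rho[K,X],\\
\nabla_LN&=-\Gamma\zeta_+^\sharp,&\nabla_LL&=0,&\nabla_LX&=\zeta_+(X)L,\\
\nabla_XN&=\zeta_-(X)N,&\nabla_XL&=\zeta_+(X)L,&\nabla_XY&=\nabla^\gamma_XY .
\end{align*}
\end{lemma}

\begin{proof}
The brackets are
$$
[N,L]=A\rho L+K,\qquad[L,X]=0,\qquad[N,X]=\tfrac12\rho^2(XA)L-\rho[K,X].
$$
The divergence of $N$ is $\vartheta=-\rho(A+u)$. From $N^\flat=\Gamma(d\rho+\frac12A\rho^2dv)$ we get
$$
dN^\flat=(d\log\Gamma-A\rho\,dv)\wedge N^\flat+\tfrac12\Gamma\rho^2dA\wedge dv .
$$
Contraction with $N$ gives $\nabla_NN=\vartheta N+Z$, where $Z=-\frac12\Gamma\rho^2\nabla A$. By Koszul's formula,
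$$
\nabla_XN=\zeta_-(X)N-\tfrac12\rho\,(\LK\gamma)(X,\cdot)^\sharp .
$$
The endomorphism $\nabla N$ takes its values in $N^\perp=\R N\oplus T\Sigma$, so
$$
\tr(\nabla N)^2=\vartheta^2+2\zeta_-(Z)+\tfrac14\rho^2|\LK\gamma|^2 .
$$
Also $\dv(\nabla_NN)=N\vartheta+\vartheta^2+\Gamma^{-1}\dv_\gamma(\Gamma Z)$. Substitution in the identity $\Ric(N,N)=\dv(\nabla_NN)-N\vartheta-\tr(\nabla N)^2$ proves (a).

Under the assumptions of (b), the distribution $N^\perp$ is integrable. Along its leaves $\nabla N=\omega\otimes N$, with $\omega(N)=\vartheta$ and $\omega(X)=\zeta_-(X)$. Thus $R(U,X)N=d\omega(U,X)N$ for $U\in N^\perp$, while $R(U,X)N\in N^\perp$ for every $U$. Taking the trace in $U$, we get
$$
\Ric(N,X)=d\omega(N,X)=\rho\,(du-\LK\zeta_-)(X).
$$
Since $\LK\zeta_-=\frac12(du+\Gamma^{-1}uK^\flat)$, this is (b). Part (c) follows from the brackets and Koszul's formula.
\end{proof}

\section{Two Carleman inequalities}

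The first one is the classical convexity inequality for abstract differential equations (compare \cite{AN}).

\begin{lemma}\label{abstract}
Let $S'$ be a symmetric differential operator on $\Sigma$, independent of $t$. Let $w$ be rapidly decreasing and vanish near $t=0$. Then, for $\lambda\geq2$,
$$
\norm{w}_{0,\lambda-1/2}\leq C\norm{w''+S'w}_{0,\lambda}.
$$
\end{lemma}

\begin{proof}
Let $\varphi=\lambda t+e^{-t}$ and $z=e^\varphi w$. Then
$$
e^\varphi(w''+S'w)=(z''+S'z+\varphi'^2z)-(2\varphi'z'+\varphi''z).
$$
The squared norm of the right-hand side is at least its cross term. After integration by parts, $S'$ disappears from that term, which equals
$$
\int4\varphi''|z'|^2+(4\varphi'^2\varphi''-\varphi'''')|z|^2\ \geq\ 3\int e^{-t}|z|^2 .
$$
It remains to note that $0\leq\varphi-\lambda t\leq1$.
\end{proof}

\begin{lemma}\label{carleman}
Assume that $\mu<0$, and let $\varphi=\lambda e^{t/14}$. There is $t_0$ such that, for large $\lambda$ and every smooth $u$ with compact support in $(t_0,\infty)\times\Sigma$,
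$$
\sum_{i\leq2}\big\|\varphi^{3/2-i}e^\varphi\nabla^iu\big\|_{L^2}\leq C\norm{e^\varphi\Box_gu}_{L^2},
$$
where $\nabla=(\partial_t,\nabla^\gamma)$.
\end{lemma}

\begin{proof}
We use the following theorem of H\"ormander \cite[Section 8.3]{Ho}. Let $P$ be a second order elliptic operator with real principal symbol $p$, and let $\phi$ be a smooth function without critical points on a compact set. Suppose that the Poisson bracket of the real and imaginary parts of $p(\xi+i\,d\phi)$ is positive wherever this symbol vanishes. Then, for large $\nu$ and $u$ supported in that set,
$$
\sum_{i\leq2}\nu^{3/2-i}\|e^{\nu\phi}\nabla^iu\|\leq C\|e^{\nu\phi}Pu\| .
$$
The constants are uniform under small smooth perturbations of $P$. The estimate is not affected by bounded terms of lower order, so it also holds for systems with scalar principal symbol on a manifold.

As $t\to\infty$, the principal part of $\Gamma|A|^{-1}\Box_g$ converges, with all its derivatives, to that of
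$$
\Big(\partial_t+\frac K{|A|}\Big)^2+q^{ij}\partial_i\partial_j,\qquad q=\frac{\Gamma}{|A|}\gamma^{-1}-\frac{K\otimes K}{A^2}>0 .
$$
Since $q$ is $K$-invariant, a change of variables by the flow of $K$ turns the symbol into $\xi_t^2+q(\xi_x)$. For this symbol and $\phi=e^{t/14}$, the bracket equals $4\phi'^2\phi''>0$ on the zero set.

After translation in $t$, H\"ormander's theorem therefore applies uniformly on the slabs $[l-1,l+1]\times\Sigma$, for all large integers $l$, with $\nu=\lambda e^{l/14}$. Apply it to $\eta_l(t)u$, where the $\eta_l$ are translates of one function and $\sum\eta_l^2=1$, and add the squares of the estimates. The commutators $[\Box_g,\eta_l]$ are of first order with bounded coefficients, so they are absorbed when $\lambda$ is large.
\end{proof}

\begin{thebibliography}{CDKL}

\bibitem[AN]{AN} S. Agmon and L. Nirenberg, \emph{Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space}, Comm. Pure Appl. Math. 20 (1967), 207--229.

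\bibitem[AIK]{AIK} S. Alexakis, A. D. Ionescu and S. Klainerman, \emph{Hawking's local rigidity theorem without analyticity}, Geom. Funct. Anal. 20 (2010), 845--869.

\bibitem[Bi]{Bi} O. Biquard, \emph{Continuation unique \`a partir de l'infini conforme pour les m\'etriques d'Einstein}, Math. Res. Lett. 15 (2008), 1091--1099.

\bibitem[Ca]{Ca} G. N. Candlish, \emph{On the smoothness of the multi-BMPV black hole spacetime}, Class. Quantum Grav. 27 (2010), 065005.

\bibitem[Co]{Co} A. Colling, \emph{Symmetries of extremal horizons}, preprint (2025).

\bibitem[CDKL]{CDKL} A. Colling, M. Dunajski, H. Kunduri and J. Lucietti, \emph{New quasi-Einstein metrics on a two-sphere}, arXiv:2403.04117.

\bibitem[CKL]{CKL} A. Colling, D. Katona and J. Lucietti, \emph{Rigidity of the extremal Kerr--Newman horizon}, Lett. Math. Phys. 115 (2025).

\bibitem[DL]{DL} M. Dunajski and J. Lucietti, \emph{Intrinsic rigidity of extremal horizons}, arXiv:2306.17512.

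\bibitem[DR]{DR} M. Durkee and H. S. Reall, \emph{Perturbations of near-horizon geometries and instabilities of Myers--Perry black holes}, Phys. Rev. D 83 (2011), 104044.

\bibitem[HH]{HH} J. B. Hartle and S. W. Hawking, \emph{Solutions of the Einstein--Maxwell equations with many black holes}, Comm. Math. Phys. 26 (1972), 87--101.

\bibitem[Ha]{Ha} S. W. Hawking, \emph{Black holes in general relativity}, Comm. Math. Phys. 25 (1972), 152--166.

\bibitem[HI]{HI} S. Hollands and A. Ishibashi, \emph{On the `stationary implies axisymmetric' theorem for extremal black holes in higher dimensions}, Comm. Math. Phys. 291 (2009).

\bibitem[HIW]{HIW} S. Hollands, A. Ishibashi and R. M. Wald, \emph{A higher dimensional stationary rotating black hole must be axisymmetric}, Comm. Math. Phys. 271 (2007), 699--722.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{Linear Partial Differential Operators}, Springer, 1963.

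\bibitem[HKS]{HKS} G. T. Horowitz, M. Kolanowski and J. E. Santos, \emph{Almost all extremal black holes in AdS are singular}, J. High Energy Phys. 01 (2023), 162.

\bibitem[HR]{HR} G. T. Horowitz and H. S. Reall, \emph{How hairy can a black ring be?}, Class. Quantum Grav. 22 (2005), 1289--1302.

\bibitem[KL]{KL} D. Katona and J. Lucietti, \emph{Supersymmetric black holes with a single axial symmetry in five dimensions}, Comm. Math. Phys. 399 (2023), 1151--1201.

\bibitem[LL]{LL} C. Li and J. Lucietti, \emph{Transverse deformations of extreme horizons}, Class. Quantum Grav. 33 (2016), 075015.

\bibitem[MI]{MI} V. Moncrief and J. Isenberg, \emph{Symmetries of higher dimensional black holes}, Class. Quantum Grav. 25 (2008), 195015.

\bibitem[Re]{Re} R. Regbaoui, \emph{Strong uniqueness for second order differential operators}, J. Differential Equations 141 (1997), 201--217.

\end{thebibliography}

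\end{document}
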